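\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Di}{{\mathbb D}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bD}{\overline{\mathcal D}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\n}{{\bf n}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\Dv}{\nabla\cdot}
\newcommand{\Sing}{\operatorname{Sing}}

\title[Partial regularity for the flow of liquid crystals]
{Partial Regularity and Its Failure for the Three-Dimensional Incompressible Flow of Liquid Crystals}
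\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The singular set of weak solutions is studied for the three-dimensional incompressible flow of nematic liquid crystals, with a unit director of unrestricted range. It is shown that partial regularity is false in the energy class. There is an unforced weak solution in a space-time cylinder, which is a strong limit of smooth solutions, whose velocity and director gradient are unbounded near every point of a set of almost full measure. It is also proved that a logarithm restores partial regularity. A suitable weak solution with $\nabla d\in L^2\log^3L$, or with $\partial_td\in L^2$, is regular outside a closed set of zero three-dimensional parabolic Hausdorff measure.
\end{abstract}

\maketitle

\section{Introduction}

In a nematic liquid crystal the elongated molecules move freely, as in a fluid, but tend to point in a common direction. In Lin's simplification \cite{Lin89} of the Ericksen--Leslie theory \cite{Er,Le}, an incompressible nematic is described by
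\begin{equation}\label{e1}
\begin{cases}
\partial_t\rho+\Dv(\rho u)=0,\qquad \Dv u=0,\\
\partial_t(\rho u)+\Dv(\rho u\otimes u)+\nabla P=\mu\Delta u-\lambda\Dv(\nabla d\odot\nabla d),\\
\partial_td+u\cdot\nabla d=\gamma(\Delta d+|\nabla d|^2d).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u\in\R^3$ the velocity, $P$ the pressure, $d\in\mathbb S^2$ the director, and $(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd$. We consider constant density and normalize $\rho=\mu=\lambda=\gamma=1$. After $\frac12|\nabla d|^2$ is absorbed into the pressure, the system becomes
\begin{equation}\label{e2}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla P=\Delta u-(\nabla d)^\top\tau,\qquad \Dv u=0,\\
\partial_td+u\cdot\nabla d=\tau,\qquad \tau:=\Delta d+|\nabla d|^2d.
\end{cases}
\end{equation}

Li and Wang \cite{LiW} proved that \eqref{e1} has strong solutions, locally in time for large data and globally for small data. For large data, strong solutions can break down \cite{HLLW,LLWWZ}. One must then work with weak solutions, and a basic question is how large their singular sets can be.

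The answer is classical for each half of \eqref{e2}. For the Navier--Stokes equations, Caffarelli, Kohn and Nirenberg \cite{CKN} showed that the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. For the harmonic map flow in three dimensions, limits of smooth or penalized flows of bounded energy are regular outside a set of finite three-dimensional parabolic measure \cite{St,CS}. This measure is zero for the stationary weak flows of Feldman \cite{Fe} and Chen--Li--Lin \cite{CLL}. Some form of stationarity is needed, because of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri}.

For the coupled system, Lin and Liu \cite{LL1,LL2} obtained weak solutions and the Caffarelli--Kohn--Nirenberg theorem when the constraint $|d|=1$ is replaced by a fixed Ginzburg--Landau penalty; see \cite{DHW} for $Q$-tensors. With the constraint, the two-dimensional theory is due to Lin, Lin and Wang \cite{LLW}. In three dimensions, Lin and Wang \cite{LW} constructed weak solutions with values in a hemisphere, and Kortum and Wang \cite{KW} treated an axisymmetric class. Hineman and Wang \cite{HW} proved an $\e$-regularity theorem in terms of the $L^3$ norms of $u$ and $\nabla d$. That norm is not controlled by the energy, and it is infinite for the point defect $x/|x|$. Partial regularity in three dimensions was posed as an open problem in \cite{HuW,HLLW}.

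In this paper we show that the expected theorem is false in the energy class, and that it becomes true when the energy bound is improved by a power of a logarithm. Both facts have the same origin. Consider a thin tube of radius $\ell$ across which $d$ covers the sphere once; we call it a \emph{string}. It has tension $4\pi$. By the Stokes paradox, the viscous drag on it at speed $V$ is only of order $V/\log(1/\ell)$. An almost straight string can therefore move at any speed, driven by its own curvature, while dissipating almost no energy. It crosses a given ball so quickly that no space-time integral at the energy level detects it. Neither half of the system has this property.

We first construct such strings as exact traveling solutions. We then switch them on and off by solving a Cauchy problem in a space variable, and send infinitely many of them through a ball. In the other direction, we show that the flux of elastic energy exceeds the energy bounds only by a logarithm. This loss is beaten by the algebraic decay in a Campanato iteration.

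The paper is arranged as follows. Section 2 contains the statements, and Section 3 two auxiliary lemmas. Strings are constructed in Section 4. The counterexample is given in Section 5, and partial regularity is proved in Section 6.

\section{Main Results}

We write $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$ for $z_0=(x_0,t_0)$, and $Q_r=Q_r(0)$. The three-dimensional parabolic Hausdorff measure is denoted by $\mathcal P^3$. We put $\n=(0,0,1)\in\mathbb S^2$ and call $(u,P,d)=(0,0,\n)$ the \emph{rest state}.

\begin{Definition}\label{df1}
A \emph{finite energy weak solution} in a bounded cylinder $\Omega\times(a,b)$ is a distributional solution of \eqref{e2} with $|d|=1$,
$$u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad d\in L^\infty_tH^1_x,\qquad \tau\in L^2_tL^2_x,\qquad P\in L^2_tL^{6/5}_x,$$
which is stationary at almost every time:
\begin{equation}\label{stat}
\Dv\big(\nabla d\odot\nabla d-\tfrac12|\nabla d|^2I\big)=(\nabla d)^\top\tau .
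\end{equation}
A point is \emph{regular} if $u$ and $\nabla d$ are essentially bounded near it. The remaining points form the relatively closed set $\Sing(u,d)$.
\end{Definition}

By \eqref{stat}, such a solution also satisfies the momentum equation in the stress form \eqref{e1}. Apart from the condition on the pressure, this is the class of \cite[Theorem 1.3]{LW} without the restriction on the range of $d$.

\begin{Theorem}\label{T1}
There is an absolute constant $C_0$ such that for every $\delta>0$ there are a closed set $\mathcal C\subset[-1,1]$ of measure at least $2-\delta$ and a finite energy weak solution in $Q_1$ with the following properties.
\begin{enumerate}
\item $\Sing(u,d)=Q_1\cap(B_1\times\mathcal C)$, and both $u$ and $\nabla d$ are essentially unbounded near each point of this set.
\item For every $t$, the fields $u(t)$ and $d(t)$ are smooth on $\overline{B_1}$, and
$$\|u(t)\|_{H^1}+\|\tau(t)\|_{L^2}+\|P(t)\|_{L^{3/2}}\le\delta,\qquad \|\nabla d(t)\|_{L^2}^2\le C_0.$$
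Moreover, $\iint_{Q_1}|\nabla d|^2\le\delta$.
\item There are smooth solutions of \eqref{e2} on $\overline{Q_1}$, obeying the same bounds, such that $(u_j,\tau_j,P_j)\to(u,\tau,P)$ in $L^\infty_t(H^1\times L^2\times L^{3/2})$ and $d_j\to d$ in $L^2_tH^1_x$.
\end{enumerate}
\end{Theorem}

In particular, no $\e$-regularity estimate of Caffarelli--Kohn--Nirenberg or Struwe type, based on space-time integrals of the energy, the dissipation and the pressure, holds even for smooth solutions.

We turn to the positive result. Our additional hypothesis is
\begin{equation}\label{L}
\min\big\{\,|u\cdot\nabla d|^2,\ |\nabla d|^2\log^3(2+|\nabla d|)\,\big\}\in L^1_{\rm loc}.
\end{equation}
Without the logarithm it would follow from the energy bound. It holds if $\partial_td\in L^2$, which is the standard assumption for the harmonic map flow. It also holds if $u$ is bounded, or if $\nabla d\in L^p$ for some $p>2$. Lemma \ref{flux} shows that \eqref{L} makes the elastic flux $\partial_td\cdot\nabla d$ locally integrable.

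\begin{Definition}\label{df2}
A finite energy weak solution is \emph{suitable} if $\partial_td\cdot\nabla d\in L^1_{\rm loc}$ and, for every nonnegative test function $\varphi$ and almost every $t$,
\begin{equation}\label{LEI}
\begin{split}
&\frac12\int(|u|^2+|\nabla d|^2)\varphi\,(t)+\int_a^t\!\!\int(|\nabla u|^2+|\tau|^2)\varphi\\
&\le\int_a^t\!\!\int\Big[\frac{|u|^2+|\nabla d|^2}2\,\partial_t\varphi+\frac{|u|^2}2\Delta\varphi+\Big(\frac{|u|^2}2+P\Big)u\cdot\nabla\varphi-\partial_td\cdot(\nabla\varphi\cdot\nabla d)\Big].
\end{split}
\end{equation}
\end{Definition}

Smooth solutions satisfy \eqref{LEI} with equality.

\begin{Theorem}\label{T2}
Every suitable weak solution satisfying \eqref{L} has $\mathcal P^3(\Sing(u,d))=0$.
\end{Theorem}

No smallness, symmetry or range condition is imposed, and point defects are allowed.

\begin{Remark}\label{r1}
The solution in Theorem \ref{T1} satisfies \eqref{LEI} with equality, provided that the integral of the elastic flux is summed over the components of $(-1,1)\setminus\mathcal C$. This series converges absolutely. The flux itself is not absolutely integrable, so the solution is not suitable in the sense of Definition \ref{df2}. We do not know whether Theorem \ref{T2} holds for suitable solutions without \eqref{L}.

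Both theorems are local, like the theory of \cite{CKN}. We do not claim that the behavior in Theorem \ref{T1} occurs for the Cauchy problem, or that \eqref{L} can be achieved for all initial data.
\end{Remark}

\section{Auxiliary Estimates}

The first lemma concerns a single time slice. Working slice by slice is an idea of Lin and Wang \cite{LW}. We use two known facts about a map $d\in H^1(B_1;\mathbb S^2)$ with $\tau\in L^2(B_1)$. First, \eqref{stat} implies the almost monotonicity inequality \cite{LW}
\begin{equation}\label{mono}
\frac1s\int_{B_s(x)}|\nabla d|^2\le C\Big(\frac1r\int_{B_r(x)}|\nabla d|^2+r\int_{B_r(x)}|\tau|^2\Big),\qquad s\le r,\quad B_r(x)\subset B_1.
\end{equation}
Second, we use Sharp's estimate \cite{Sh} for systems with an antisymmetric potential, in dimension three and with an $L^2$ right-hand side. If $\sup_{x,s}s^{-1}\int_{B_s(x)\cap B_{3/4}}|\nabla d|^2$ is below an absolute constant, it gives
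\begin{equation}\label{sharp}
\|\nabla d\|_{L^4(B_{1/2})}\le C\big(\|\nabla d\|_{L^2(B_1)}+\|\tau\|_{L^2(B_1)}\big).
\end{equation}

\begin{Lemma}\label{slice}
Let $d$ be as above and satisfy \eqref{stat}. Put $E=\int_{B_1}|\nabla d|^2$ and $\Theta=E+E^{1/2}\|\tau\|_{L^2(B_1)}$. There is an absolute $\e_1>0$ with the following properties.
\begin{enumerate}
\item If $\Theta\le\e_1$, then \eqref{sharp} holds.
\item If $\Theta>\e_1$, $\Lambda\ge1$, and $\log(2+|\nabla d|)\le\Lambda$ on a set $S\subset B_{1/2}$, then
$$\int_S|u||\nabla d|^2\le C\|u\|_{H^1(B_1)}\Big(\Lambda\Theta\int_S|\nabla d|^2\Big)^{1/2}\qquad\text{for all }u\in H^1(B_1).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $r=\min\{1/4,E^{1/2}/\|\tau\|_{L^2}\}$. Using \eqref{mono} for $s\le r$, and the bound $E/s\le E/r$ for $s>r$, we obtain
\begin{equation}\label{morrey}
\int_{B_s(x)\cap B_1}|\nabla d|^2\le C\Theta s,\qquad x\in B_{3/4},\quad s>0.
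\end{equation}
This proves (1).

For (2), let $\nu=1_S|\nabla d|^2dx$ and $x\in S$. The ball $|x-y|<e^{-\Lambda}$ contributes at most $C$ to $\int|x-y|^{-1}d\nu(y)$. By \eqref{morrey}, each of the remaining $O(\Lambda)$ dyadic annuli contributes at most $C\Theta$. Hence $\|\nu\|_{\dot H^{-1}}^2\le C\Lambda\Theta\,\nu(S)$. Pairing $\nu$ with a cutoff of $|u|$ gives the claim.
\end{proof}

The second lemma connects a small traveling solution to the rest state. If $(U,P,d)$ is a steady solution of \eqref{e2}, then its Galilean transform
\begin{equation}\label{gal}
\big(U(x+te_1)-e_1,\ P(x+te_1),\ d(x+te_1)\big)
\end{equation}
is again a solution. We shall use the stereographic coordinate $W\in\C$ defined by $d=(2W,1-|W|^2)/(1+|W|^2)$. In this coordinate the director equation is
\begin{equation}\label{stereo}
\partial_tW+u\cdot\nabla W=\Delta W-\frac{2\overline W}{1+|W|^2}\sum_i(\partial_iW)^2,
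\end{equation}
and $(\nabla d)^\top\tau=4(1+|W|^2)^{-2}\operatorname{Re}\big[\,\overline{(\partial_tW+u\cdot\nabla W)}\,\nabla W\big]$.

\begin{Lemma}\label{glue}
There is an absolute constant $C_1\ge1$ with the following property. Let $\sigma\ge1$, $N=C_1\sigma$, and let $J$ be a compact interval of length one. Let $(U_j,P_j,d_j)$ be smooth steady solutions converging to $(e_1,0,\n)$ in $C^\infty$ on $\bigcup_{t\in J}\overline{B_N(te_1)}$. Then, for large $j$, there are smooth solutions on $\overline{B_\sigma}\times J$ that coincide with the Galilean transforms \eqref{gal} near one prescribed endpoint of $J$, and with the rest state near the other. They converge to the rest state in $C^\infty$.
\end{Lemma}

\begin{proof}
Step 1 is the classical induction for analyticity \cite{Fr}; we repeat it because the radius matters. In Step 2 we cut off Cauchy data by a Gevrey function, as in \cite{Lit}, and use norms similar to those of \cite{LR}. We omit the index $j$.

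\emph{Step 1: analyticity.} Let $\Phi=(U-e_1,W)$. It solves a Stokes system and a Poisson equation with right-hand side $\partial_1\Phi+\mathcal N(\Phi,\nabla\Phi)$, where $\mathcal N$ is real analytic and vanishes to second order at the origin. Let $\|\cdot\|_{k,s}$ denote the $C^{k,1/2}$ norm on $B_s(te_1)$. The interior Schauder estimates give, with an absolute constant,
$$\|\nabla\partial^\beta\Phi\|_{1,s-\eta}\le C(1+\eta^{-1})\big(\|\partial^\beta\Phi\|_{1,s}+\|\partial^\beta\mathcal N\|_{0,s}\big).$$
Set
$$M_n=\max_{|\beta|=n}\sup_{0<h<N}h^n\|\partial^\beta\Phi\|_{1,N-h},\qquad M_n'=\max_{|\beta|=n}\sup_{0<h<N}h^n\|\partial^\beta\mathcal N\|_{0,N-h}.$$
Taking $\eta=h/(n+1)$, we find $M_{n+1}\le C(n+1+N)(M_n+M_n')$.

By the Leibniz rule, $\sum M_n'z^n/n!$ is majorized by $\mathcal F(\sum M_nz^n/n!)$, where $\mathcal F(s)=Cs^2/(1-Cs)$. Thus $\sum M_nz^n/n!$ is majorized by the solution of
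$$f'=C\Big(z\frac{d}{dz}+N+1\Big)\big(f+\mathcal F(f)\big),\qquad f(0)=M_0.$$
This equation is regular near $f=0$ for $|z|\le1/(2C)$. If $M_0$ is small in terms of $N$, its solution is holomorphic on that disc and bounded by $C_NM_0$. Recovering $\nabla P$ from the equation, we conclude that
\begin{equation}\label{ana}
|\partial^\beta(\Phi,P)(te_1)|\le o(1)\,|\beta|!\,(C_2/N)^{|\beta|},\qquad t\in J.
\end{equation}
Here $C_2$ is absolute, and $o(1)\to0$ as $j\to\infty$, uniformly in $\beta$ and $t$.

\emph{Step 2: a Cauchy problem in $x_3$.} Let $r=2\sigma$, and let $K$ be a large absolute constant. For formal series $f=\sum_\beta f_\beta(t)x^\beta/\beta!$ with $f_\beta\in C^\infty(J)$, put
$$\|f\|=\sum_{\beta,i}\frac{r^{\beta_3}(Kr)^{\beta_1+\beta_2+2i}}{(|\beta|+2i)!}\sup_J|\partial_t^if_\beta|.$$
This is a Banach algebra norm, because $\binom\beta{\beta'}\binom i{i'}\le\binom{|\beta|+2i}{|\beta'|+2i'}$. It controls every $C^k$ norm on $\overline{B_\sigma}\times J$. Write $\cI=\int_0^{x_3}$, and let a prime on a vector or an operator refer to the variables $x_1,x_2$. Comparison of the weights shows that
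\begin{equation}\label{ops}
\|\cI f\|\le r\|f\|,\qquad \|\cI\partial_1f\|,\ \|\cI\partial_2f\|\le K^{-1}\|f\|,\qquad \|\cI^2\partial_tf\|\le K^{-2}\|f\|.
\end{equation}

System \eqref{e2} can be written as
\begin{align*}
\partial_3^2W&=\partial_tW-\Delta'W+\mathcal N_1,& \partial_3^2u'&=\partial_tu'-\Delta'u'+\nabla'P+\mathcal N_2,\\
\partial_3u_3&=-\nabla'\cdot u',& \partial_3P&=-\partial_3\nabla'\cdot u'+\Delta'u_3-\partial_tu_3+\mathcal N_3.
\end{align*}
The $\mathcal N_i$ are analytic functions of $(u,\nabla u,W,\nabla W,\partial_tW)$ that vanish to second order at the origin. We prescribe $W,\partial_3W,u',\partial_3u',u_3,P$ on $\{x_3=0\}$ to be $\chi(t)$ times the corresponding traces of \eqref{gal}. Here $\chi$ is a Gevrey function of order $3/2$, equal to $1$ near the prescribed endpoint of $J$ and to $0$ near the other.

Choose $C_1=8C_2K$, so that $C_2/N=1/(4Kr)$. On \eqref{gal} we have $\partial_t=\partial_1$. Also $(|\beta|+i)!/(|\beta|+2i)!\le1/i!$, and $\chi$ and its derivatives have finite norm. Hence \eqref{ana} shows that the Cauchy data, and their derivatives up to order three, have norm $o(1)$.

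Take $F=(\partial_3^2W,\partial_3^2u',\partial_3P)$ as the unknown. Up to terms determined by the data,
$$W=\cI^2F_1,\qquad u'=\cI^2F_2,\qquad P=\cI F_3,\qquad u_3=-\cI^3\nabla'\cdot F_2.$$
The system becomes a fixed point equation for $F$. By \eqref{ops}, its linear part has norm at most $C/K\le1/2$, and all arguments of the $\mathcal N_i$ are bounded by $C_r\|F\|+o(1)$. The contraction principle gives a solution with $\|F\|=o(1)$.

Every occurrence of $F$ on the right-hand side carries at least one $\cI$. Thus the Taylor coefficients in $x_3$ are determined recursively from the Cauchy data, by operations that are local in $t$. The solution therefore vanishes on the interval where $\chi=0$. On the interval where $\chi=1$ it has the same Taylor series as \eqref{gal}, and so coincides with \eqref{gal} by analyticity.
\end{proof}

\section{Existence of Strings}

Let $\Sigma$ be the $x_3$-axis. In this section we construct strings that stay at rest in a uniform stream.

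\begin{Proposition}\label{P1}
For every $R\ge1$ there are smooth steady solutions $(U_j,P_j,d_j)$ of \eqref{e2} in $B_R$ such that, as $j\to\infty$:
\begin{enumerate}
\item $\|U_j-e_1\|_{H^1}+\|\tau_j\|_{L^2}+\|P_j\|_{L^{3/2}}\to0$;
\item $(U_j,P_j,d_j)\to(e_1,0,\n)$ in $C^\infty_{\rm loc}(B_R\setminus\Sigma)$, and $|\nabla d_j|^2dx$ converges weakly to $8\pi$ times the length measure on $\Sigma$;
\item every point of $\Sigma\cap B_{R/2}$ lies within $1/j$ of a point where $|\nabla d_j|\ge j$ and $|U_j|\le1/2$.
\end{enumerate}
\end{Proposition}

Throughout this section constants may depend on $R$, but not on the thickness $\ell$ of the string.

\subsection{Reduction to the plane}
Identify the plane $\{x_3=0\}$ with $\C$, and let $\Di$ be the disc of radius $2R$ about the origin. For a small vector $\kappa\in\R^2$ put $a=1+\kappa\cdot x$. We look for solutions that are axisymmetric about the distant line $\{a=0\}$, with no swirl and with a director that does not depend on the angle. If $\kappa=0$, this means independence of $x_3$. Their restrictions $(v,P,m)$ to $\Di$ must solve
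\begin{gather}
-\frac1a\Dv(a\nabla v)+\frac{(\kappa\cdot v)\kappa}{a^2}+v\cdot\nabla v+(\nabla m\odot\nabla m)v+\nabla P=0,\qquad \Dv(av)=0,\label{fl}\\
\Delta m+|\nabla m|^2m=b\cdot\nabla m,\qquad b:=v-\kappa/a.\label{dir}
\end{gather}
The curvature vector $\kappa$ is one of the unknowns.

For small $\ell>0$ set
$$L=\log(1/\ell),\qquad \e=L^{-1/3},\qquad \vr=(\ell^2+|x|^2)^{1/2},\qquad \alpha=\ell/\vr^2.$$
We write $m$ in terms of a small function $\phi:\Di\to\C$ by
$$\frac1W=w=\frac{x+\ell\phi}{\ell-\bar x\phi}.$$
Thus $\phi$ is the stereographic coordinate of $m$ in a frame that rotates with the harmonic map $w=x/\ell$. With $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$, define
$$\cD f=\vr^2\partial(\vr^{-2}f),\qquad \bD f=\vr^{-2}\bar\partial(\vr^2f),\qquad p=\cD\phi+\alpha,\qquad q=\bD\phi+\alpha\phi^2.$$
Differentiation gives $\partial w=kp$ and $\bar\partial w=kq$, where $k=\vr^2/(\ell-\bar x\phi)^2$. It also gives
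$$\frac{\partial k}{k}-\frac{2\bar w\,\partial w}{1+|w|^2}=-\frac{\bar x}{\vr^2}-\frac{2\bar\phi p}{1+|\phi|^2}.$$
The coordinate form \eqref{stereo} of the tension field is valid for $w$ as well. Regarding vectors as complex numbers, we find that \eqref{dir} is equivalent to
\begin{equation}\label{phi}
4\cD q-\frac{8\bar\phi\,pq}{1+|\phi|^2}=bp+\bar bq.
\end{equation}
Moreover, for every vector $\xi$,
\begin{equation}\label{grad}
|\xi\cdot\nabla m|=\frac{2|\xi p+\bar\xi q|}{1+|\phi|^2},\qquad |\nabla m|^2=\frac{8(|p|^2+|q|^2)}{(1+|\phi|^2)^2}.
\end{equation}
We use the norms
$$\|\phi\|_{\cX}=\sup_{\Di}\big(\vr^{-3/4}|\phi|+\vr^{1/4}|\nabla\phi|\big),\qquad \|h\|_{\cY}=\|h/\omega\|_{L^4(\Di)},\qquad \omega=1+\ell^{1/2}/\vr.$$
Note that
\begin{equation}\label{wts}
\|\alpha\|_{\cY}+\|\omega/\vr\|_{L^{4/3}(\Di)}+\sup_{\Di}\omega\vr^{1/2}\le C.
\end{equation}

\subsection{The linearized director equation}

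\begin{Lemma}\label{lin}
For small $\ell$ there is a bounded linear map $h\mapsto(\phi,c)$ from $L^4(\Di)$ to $W^{2,4}(\Di)\times\C$ such that
$$\mathcal A\phi:=(4\cD\bD-\cD-\bD)\phi=h+c\alpha,\qquad \|\phi\|_{\cX}+|c|\le C\|h\|_{\cY}.$$
\end{Lemma}

\begin{proof}
Let $\|h\|_{\cY}=1$. We first invert $4\cD\bD$. Put $g=(h+c\alpha)/(4\vr^2)$ on $\Di$ and $g=0$ elsewhere, and choose $c$ so that $\int g=0$. By \eqref{wts}, $\int|h|/\vr^2\le C/\ell$, while $\int_{\Di}\alpha/\vr^2\ge1/(C\ell)$. Hence $|c|\le C$. H\"older's inequality and \eqref{wts} then give
$$\int\vr|g|\le C,\qquad \int_{|y-x|<\vr(x)/2}\frac{|g(y)|}{|x-y|}\,dy\le C\vr(x)^{-2}.$$
The function
$$\psi(x)=\frac1\pi\int\frac{g(y)}{\bar x-\bar y}\,dy=\frac1\pi\int\frac{\bar y\,g(y)}{\bar x(\bar x-\bar y)}\,dy$$
satisfies $\partial\psi=g$. Using the first formula for $|x|\le\ell$ and the second for $|x|>\ell$, we obtain $|\psi|\le C\vr^{-2}$.

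Next let $\Xi(x,y)=1$ for $|y|<\ell$ and $\Xi(x,y)=(x/y)^3$ otherwise, and put
$$\Psi(x)=\frac1\pi\int_{2\Di}\frac{\Xi(x,y)}{x-y}\,\vr(y)^4\psi(y)\,dy.$$
In $2\Di$ we have $\bar\partial\Psi=\vr^4\psi$ and
$$|\Psi|\le C\vr^3+C|x|^3\int_{2\Di}\frac{dy}{|y||x-y|}\le C\vr^{11/4}.$$
Thus $\phi_1=\Psi/\vr^2$ satisfies $4\cD\bD\phi_1=4\vr^2g$ and $|\phi_1|\le C\vr^{3/4}$. The interior $W^{2,4}$ estimate on $B_{\vr(x)/2}(x)$ gives
$$|\nabla\phi_1|\le C(\vr^{-1/4}+\omega\vr^{1/2})\le C\vr^{-1/4}\quad\text{in }\Di.$$

We now correct for the drift. The function $h_1=(\cD+\bD)\phi_1$ satisfies $|h_1|\le C\vr^{-1/4}$, so it is bounded in $L^4$. Solve the Dirichlet problem for
$$\Delta G-\partial_1G=-(\bar x/x)h_1\quad\text{in }\Di.$$
Subtract a combination of the homogeneous solutions $1,x_2,e^{x_1}$ so that $G(0)=\nabla G(0)=0$. Since $W^{2,4}\subset C^{1,1/2}$, we have $|G|\le C|x|^{3/2}$ and $|\nabla G|\le C|x|^{1/2}$. Then $\phi_2=-x^2G/\vr^2$ has $\|\phi_2\|_{\cX}\le C$, and
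$$\mathcal A\phi_2=\frac{|x|^2}{\vr^2}h_1-\frac{8\ell^2x}{\vr^4}\bar\partial G+\frac{2\ell^2x}{\vr^4}G=h_1+O(\ell^2\vr^{-5/2}).$$
Therefore $\mathcal A(\phi_1+\phi_2)=h+c\alpha$ up to an error, linear in $h$, whose $\cY$ norm is at most $C\ell^{1/2}$. A Neumann series removes this error.
\end{proof}

\subsection{The fluid}

\begin{Lemma}\label{fluid}
Let $\ell$ be small, $\|\phi\|_{\cX}\le\e$ and $|\kappa|\le\e$. Then \eqref{fl} has a solution $v\in H^1(\Di)$, depending continuously on $(\phi,\kappa)\in C^1(\overline{\Di})\times\R^2$, such that
\begin{equation}\label{vest}
\|v-e_1\|_{H^1}\le C\e,\qquad \|\alpha v\|_{L^2}+\|\alpha v\|_{\cY}\le CL^{-1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{grad}, the nonnegative matrix $\mathcal M=\nabla m\odot\nabla m$ satisfies
$$|\mathcal M|\le C(\alpha^2+\e^2\vr^{-1/2})\ \text{ in }\Di,\qquad \mathcal M\ge C^{-1}\ell^{-2}I\ \text{ in }B_\ell.$$
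Let $\zeta=L^{-1}\log(\vr/\ell)$ and $v_0=a^{-1}(\partial_2,-\partial_1)(x_2\zeta)$. Then $\Dv(av_0)=0$, and
$$|v_0|\le CL^{-1}\big(1+\log(\vr/\ell)\big),\qquad \|v_0-e_1/a\|_{H^1}\le CL^{-1/2}.$$
We seek $v=v_0+y$ with $y\in H^1_0(\Di)$ and $\Dv(ay)=0$, using the norm
$$\|y\|_*^2=\int_{\Di}|\nabla y|^2+\ell^{-2}\int_{B_\ell}|y|^2.$$
The Sobolev--Poincar\'e inequality on dyadic discs gives
$$s^{-1/2}\|y\|_{L^4(B_s)}\le C\big(1+\log(s/\ell)\big)\|y\|_*,\qquad \ell\le s\le2R.$$
Summing over dyadic annuli, we obtain
\begin{equation}\label{hardy}
\|\alpha y\|_{L^2}+\|\alpha y\|_{\cY}\le C\|y\|_*,\qquad \|\alpha v_0\|_{L^2}+\|\alpha v_0\|_{\cY}\le CL^{-1}.
\end{equation}

Consider the weak form of \eqref{fl} with respect to the measure $a\,dx$. Its linearization at $v_0$ is coercive for $\|\cdot\|_*$, uniformly in $\ell$. Indeed, $v_0\cdot\nabla$ is skew-symmetric, $\|\nabla v_0\|_{L^2}\le C\e$, and $\mathcal M$ has the lower bound above. The quadratic term is uniformly bounded.

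It remains to estimate the residual of $v_0$. If $\mathcal M$ is omitted, the field $e_1/a$ solves \eqref{fl} up to the constant vector $-\kappa_1e_1$, which is a gradient, and an error $O(|\kappa|^2)$. By \eqref{hardy}, the term $\mathcal Mv_0$ has dual norm at most $C(L^{-1}+\e^2)$. Hence the whole residual has dual norm at most $C(L^{-1/2}+\e^2)\le CL^{-1/2}$.

The Lax--Milgram lemma and the contraction principle give a unique small solution, and $\|y\|_*\le CL^{-1/2}$. Taking $ay$ as the unknown shows that it depends continuously on $(\phi,\kappa)$. Finally, \eqref{vest} follows from \eqref{hardy}.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Equation \eqref{phi} can be written as $\mathcal A\phi=h-\kappa\alpha$, where
$$h=\alpha v+\alpha\kappa\Big(1-\frac1a\Big)+(b-1)\cD\phi+(\bar b-1)\bD\phi+\bar b\alpha\phi^2-4\cD(\alpha\phi^2)+\frac{8\bar\phi\,pq}{1+|\phi|^2}.$$
Let $\|\phi\|_{\cX}\le\e$ and $|\kappa|\le\e$, and let $v$ be given by Lemma \ref{fluid}. The first term of $h$ has $\cY$ norm at most $CL^{-1/2}$. The third and fourth have $\cY$ norm at most
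$$C\e\|b-1\|_{L^{12}}\|\vr^{-1/4}\|_{L^6}\le C\e^2.$$
The others are bounded pointwise by $C\e^2(1+\alpha+\alpha|v|)$. Thus $\|h\|_{\cY}\le CL^{-1/2}$.

Let $(\tilde\phi,c)$ be the image of $h$ under Lemma \ref{lin}. Since $L^{-1/2}\ll\e$, the map $(\phi,\kappa)\mapsto(\tilde\phi,-c)$ sends the closed convex set $\{\|\phi\|_{\cX}\le\e,\ |\kappa|\le\e\}$ of $C^1(\overline{\Di})\times\C$ into itself. It is continuous, and it is compact because $W^{2,4}(\Di)$ embeds compactly in $C^1(\overline{\Di})$. Schauder's theorem gives a solution of \eqref{fl}--\eqref{dir}. By elliptic regularity it is smooth in $\Di$.

Now let $\ell\to0$. By \eqref{grad} and \eqref{vest},
$$\|v-e_1\|_{H^1}+\|v\cdot\nabla m\|_{L^2}\to0,\qquad |\nabla m|^2dx\rightharpoonup8\pi\delta_0.$$
Hence $\mathcal Mv\to0$ in $L^1(\Di)\subset W^{-1,3/2}(\Di)$, and \eqref{fl} shows that $\nabla P\to0$ in $W^{-1,3/2}$. If $P$ has mean zero, it follows that $P\to0$ in $L^{3/2}$. Away from the origin, $W=(\ell-\bar x\phi)/(x+\ell\phi)\to0$ in $C^1$, so interior estimates give $(v,P,m)\to(e_1,0,\n)$ in $C^\infty_{\rm loc}(\Di\setminus\{0\})$. On $B_\ell$ we have $|\nabla m|\ge1/(C\ell)$, while the mean of $|v|^2$ over $B_\ell$ tends to zero by \eqref{vest}.

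Finally, extend the solution to $B_R\subset\R^3$ by the symmetry. Its tension field is the extension of $v\cdot\nabla m$. As $\kappa\to0$, the cylindrical coordinates and frame converge smoothly on $B_R$ to the Cartesian ones. Therefore (1)--(3) hold along a suitable sequence $\ell_j\to0$. \qed

\section{Failure of Partial Regularity}

We first construct a smooth solution in which one string sweeps across a plane and leaves nothing behind.

\begin{Proposition}\label{P2}
There is an absolute constant $C_0$ such that for every $\eta>0$ there is a smooth solution of \eqref{e2} on $\overline{B_3}\times\R$ with the following properties.
\begin{enumerate}
\item It is the rest state for $|t|\ge\eta$.
\item For all $t$, $\|u\|_{H^1}+\|\tau\|_{L^2}+\|P\|_{L^{3/2}}\le\eta$ and $\|\nabla d\|_{L^2}^2\le C_0$.
\item Every point of $B_2\cap\{x_2=0\}$ lies within $\eta$ of a point at which, at some time, both $|u|$ and $|\nabla d|$ exceed $1/\eta$.
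\end{enumerate}
\end{Proposition}

\begin{proof}
Let $s$ be large, $\sigma=3s$ and $N=C_1\sigma$. Apply Proposition \ref{P1} with $R=4N+4$. On $\overline{B_\sigma}\times[-2N,2N]$ use the Galilean transform \eqref{gal} of the $j$-th solution.

For $2N\le|t|\le2N+1$, the balls $\overline{B_N(te_1)}$ lie in $B_R\setminus\Sigma$. So, for large $j$, Lemma \ref{glue} continues the solution smoothly to the rest state on both time intervals. We obtain a smooth solution on $\overline{B_\sigma}\times\R$ that is at rest for $|t|\ge2N+1$. As $j\to\infty$, uniformly in $t$,
$$\|u\|_{H^1(B_\sigma)}+\|\tau\|_{L^2(B_\sigma)}+\|P\|_{L^{3/2}(B_\sigma)}\to0,\qquad \int_{B_\sigma}|\nabla d|^2\le16\pi\sigma+o(1).$$
At time $t\in[-2s,2s]$ the string is close to the line $\Sigma-te_1$. By Proposition \ref{P1}(3), near each point of this line in $B_{2s}$ there is a point where $|\nabla d|\ge j$ and $|u|\ge1/2$.

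Rescale to $\big(su(sx,s^2t),\,s^2P(sx,s^2t),\,d(sx,s^2t)\big)$. The new solution is defined on $\overline{B_3}\times\R$ and is at rest for $|t|\ge(6C_1s+1)/s^2$. It satisfies $\int_{B_3}|\nabla d|^2\le48\pi+o(1)$, and its speed is at least $s/2$ at the points just described. Choose first $s$ and then $j$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $\delta<1$ and $C_0\ge1$. Let $\mathcal C\subset[-1,1]$ be a Cantor set containing $\pm1$, whose complementary intervals $G_1,G_2,\dots$ have total length at most $\delta/C_0$.

Inside $G_i$ choose $2i+1$ disjoint compact intervals of length $2\eta_i$, where $\eta_i\le\delta/i$. Label them by the numbers $h\in\{-1,-1+1/i,\dots,1\}$. On the interval with label $h$, place the solution of Proposition \ref{P2} with $\eta=\eta_i$, translated in time and by $he_2$ in space, and restricted to $\overline{B_1}$. At all other times take the rest state. This defines $(u,P,d)$, and (2) holds.

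Let $(u_j,P_j,d_j)$ agree with $(u,P,d)$ on $G_1\cup\dots\cup G_j$ and be the rest state elsewhere. It is a smooth solution on $\overline{Q_1}$. Since $\eta_i\to0$ and $\sum_{i>j}|G_i|\to0$, the convergence in (3) holds. It is strong enough to pass to the limit in \eqref{e2}. Identity \eqref{stat} holds at every time, because $d(t)$ is smooth. So $(u,P,d)$ is a finite energy weak solution.

The solution is smooth on each $\overline{B_1}\times G_i$. Now let $x\in B_1$ and $t\in\mathcal C$. Every neighborhood of $t$ contains intervals $G_i$ with arbitrarily large $i$. During such an interval, one of the swept planes passes within $1/i$ of $x$. Hence there is a point within $(1+\delta)/i$ of $x$ at which $|u|$ and $|\nabla d|$ both exceed $i$. By continuity they do so on an open set. This proves (1).
\end{proof}

To verify Remark \ref{r1}, note that \eqref{LEI} is an identity on each $G_i$, with zero energy at both endpoints. All its terms except the elastic flux are absolutely integrable on $Q_1$, so the flux integrals over the $G_i$ form an absolutely convergent series. If the flux were locally integrable, the localized energy would have locally bounded variation in time. This is impossible, because a string crosses the center of the ball during every $G_i$.

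\section{Partial Regularity}

We now prove Theorem \ref{T2}. The outline is the familiar decay scheme of \cite{CKN,Lin98,Fe}. The new point is the estimate of the elastic flux.

Let $\mathcal S$ be the set where the minimum in \eqref{L} is attained by the first entry. For a fixed center and $r\le1$, define
\begin{align*}
A(r)&=\operatorname*{ess\,sup}_{|t-t_0|<r^2}\frac1r\int_{B_r}(|u|^2+|\nabla d|^2),\qquad \Pi(r)=\frac1{r^3}\int_{t_0-r^2}^{t_0+r^2}\inf_{c\in\R}\|P-c\|_{L^{6/5}(B_r)}^2dt,\\
I(r)&=\frac1{r^3}\iint_{Q_r}(|u|^2+|\nabla d|^2)+\frac1r\iint_{Q_r}(|\nabla u|^2+|\tau|^2),\\
\Gamma_1(r)&=\frac1r\iint_{Q_r\cap\mathcal S}|u\cdot\nabla d|^2,\qquad \Gamma_2(r)=\frac1{r^3}\iint_{Q_r\setminus\mathcal S}|\nabla d|^2\log^3(2+|\nabla d|).
\end{align*}
Put $Z=A+I+\Pi$. The quantities $A,I,\Pi,\Gamma_1$ are scale invariant. When $Q_r$ is rescaled to $Q_1$, together with $\mathcal S$, the logarithm in $\Gamma_2$ can only decrease. It therefore suffices to prove each estimate for $r=1$, and we then omit the argument.

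\subsection{The elastic flux}
Let $\Theta(t)$ be as in Lemma \ref{slice}, and set
$$\mathcal B=\{t\in(-1,1):\Theta(t)>\e_1\},\qquad I_{\mathcal B}=\int_{\mathcal B}\int_{B_1}|\nabla d|^2.$$

\begin{Lemma}\label{flux}
Every finite energy weak solution in $Q_1$ satisfies
\begin{gather}
\iint_{Q_{1/2}}|u|^3+\iint_{Q_{1/2}\cap\{t\notin\mathcal B\}}|\nabla d|^3\le CA^{1/2}I,\label{cubic}\\
\iint_{Q_{1/2}}|u\cdot\nabla d||\nabla d|\le C\Big(A^{1/2}I+(\Gamma_1I_{\mathcal B})^{1/2}+A^{1/2}I^{3/4}I_{\mathcal B}^{1/20}\Gamma_2^{1/5}\Big).\label{fluxest}
\end{gather}
\end{Lemma}

\begin{proof}
Estimate \eqref{cubic} follows from $\|f\|_{L^3}^3\le\|f\|_{L^2}\|f\|_{L^4}^2$, Sobolev's inequality and Lemma \ref{slice}(1). It also bounds the part of \eqref{fluxest} with $t\notin\mathcal B$. The part with $t\in\mathcal B$ that lies in $\mathcal S$ is at most $(\Gamma_1I_{\mathcal B})^{1/2}$.

Divide what remains into the sets $S_j$, $j\ge0$, on which $2^{j-1}\le\log(2+|\nabla d|)<2^j$. Let $E_j(t)$ be the integral of $|\nabla d|^2$ over the slice of $S_j$ at time $t$. Then
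$$\int\Theta^2dt\le CAI,\qquad \int E_j^2\,dt\le CA\min\{I_{\mathcal B},8^{-j}\Gamma_2\}\le CA\,I_{\mathcal B}^{1/5}(8^{-j}\Gamma_2)^{4/5}.$$
Lemma \ref{slice}(2) and H\"older's inequality in time give
\begin{align*}
\iint_{S_j}|u||\nabla d|^2&\le C2^{j/2}I^{1/2}\Big(\int\Theta^2dt\Big)^{1/4}\Big(\int E_j^2\,dt\Big)^{1/4}\\
&\le C2^{-j/10}A^{1/2}I^{3/4}I_{\mathcal B}^{1/20}\Gamma_2^{1/5}.
\end{align*}
Summing over $j$ completes the proof.
\end{proof}

\subsection{Decay}

\begin{Lemma}\label{decay}
There are absolute constants $\theta\in(0,1/8)$ and $\e_2>0$ such that every suitable weak solution in $Q_1$ with $Z+Z\Gamma_1+Z^2\Gamma_2\le\e_2$ satisfies $Z(\theta)\le\theta^{3/2}Z$.
\end{Lemma}

\begin{proof}
For small $Z$, every $t\in\mathcal B$ has $\|\nabla d\|_{L^2}^2\|\tau\|_{L^2}^2\ge\e_1^2/4$. Hence $|\mathcal B|\le CZ^2$ and $I_{\mathcal B}\le CZ^3$. By \eqref{fluxest},
\begin{equation}\label{flux2}
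\iint_{Q_{1/2}}|u\cdot\nabla d||\nabla d|\le CZ\big(Z^{1/2}+(Z\Gamma_1)^{1/2}+(Z^2\Gamma_2)^{1/5}\big).
\end{equation}

In the following potentials, all sources are extended by zero outside $Q_1$. Let $f=(\nabla d)^\top\tau$, and write $P=P_1+P_2$ with
$$P_1=(-\Delta)^{-1}\big(\Dv\Dv(u\otimes u)+\Dv f\big).$$
Then $P_2$ is harmonic in $B_1$, and
\begin{gather*}
\|P_1\|_{L^2_tL^{6/5}_x(Q_1)}\le C\big(\|u\|_{L^4_tL^{12/5}_x}^2+\|f\|_{L^2_tL^1_x}\big)\le CZ,\\
\|\nabla P_2\|_{L^2_tL^\infty_x(B_{3/4})}\le CZ^{1/2}.
\end{gather*}
Consequently,
\begin{equation}\label{pres}
\Pi(\theta)\le C\theta^4Z+C_\theta Z^2.
\end{equation}

Let $u_1$ be the heat potential of $-\Dv(u\otimes u)-\nabla P_1-f$, and $d_1$ the heat potential of $|\nabla d|^2d-u\cdot\nabla d$. Then
$$\|u_1\|_{L^1(Q_1)}+\|\nabla d_1\|_{L^1(Q_1)}\le CZ.$$
The functions $d-d_1$ and $u-u_1+\int_0^t\nabla P_2\,ds$ solve the heat equation. Hence
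$$|u-u_1|+|\nabla(d-d_1)|\le CZ^{1/2}\quad\text{in }Q_{1/2}.$$
Together with \eqref{cubic}, this bounds $u_1$ and $1_{\{t\notin\mathcal B\}}\nabla d_1$ by $CZ^{1/2}$ in $L^3(Q_{1/2})$. We interpolate between $L^1$ and $L^3$, and use $I_{\mathcal B}\le CZ^3$ for the remaining times. This gives
\begin{equation}\label{L2}
\iint_{Q_{2\theta}}(|u|^2+|\nabla d|^2)\le C\theta^5Z+CZ^{5/4}.
\end{equation}
It follows that
\begin{equation}\label{pu}
\begin{split}
\frac1{\theta^2}\iint_{Q_{2\theta}}|P-P_2(0,t)||u|&\le C_\theta\|P_1\|_{L^2_tL^{6/5}_x}\|u\|_{L^2_tL^6_x}+C\theta^{1/2}Z^{1/2}\|u\|_{L^2(Q_{2\theta})}\\
&\le C\theta^3Z+C_\theta Z^{9/8}.
\end{split}
\end{equation}

Now use \eqref{LEI} with $\varphi=\zeta^2$, where $\zeta$ is a standard cutoff for $Q_\theta$ in $Q_{2\theta}$. Substitute $\partial_td=\tau-u\cdot\nabla d$ in the flux, and absorb the term containing $\tau$ by Young's inequality. From \eqref{cubic} and \eqref{flux2}--\eqref{pu} we obtain
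$$Z(\theta)\le C\theta^2Z+C_\theta Z\big(Z^{1/8}+(Z\Gamma_1)^{1/2}+(Z^2\Gamma_2)^{1/5}\big).$$
Choose first $\theta$ and then $\e_2$ small.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $H=I+\Pi+\Gamma_1+\Gamma_2$. We claim that a point $z_0$ is regular if
\begin{equation}\label{crit}
\limsup_{r\to0}H(z_0,r)<\e_3,
\end{equation}
where $\e_3$ is a small absolute constant.

By \eqref{LEI}, Lemma \ref{flux} and $I_{\mathcal B}\le I$, we have
$$A(r/4)\le CH(r)\big(1+A(r)^{1/2}\big)\le\tfrac12A(r)+C\e_3$$
for all small $r$. Iteration gives a radius $r_0$ with $(Z+\Gamma_1+\Gamma_2)(z_0,2r_0)\le C\e_3$. Thus the hypothesis of Lemma \ref{decay} holds at scale $r_0$ for every center in $Q_{r_0}(z_0)$.

That hypothesis is preserved under iteration. Indeed, $Z(\theta r)\le\theta^{3/2}Z(r)$, whereas
$$\Gamma_1(\theta r)\le\theta^{-1}\Gamma_1(r),\qquad \Gamma_2(\theta r)\le\theta^{-3}\Gamma_2(r).$$
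Hence $Z(z,r)\le C(r/r_0)^{3/2}$ for all these centers and all $r\le r_0$. In particular, in a cylinder $Q$ around $z_0$,
\begin{equation}\label{sub}
\int_{B_r(x)}(|u|^2+|\nabla d|^2)(t)\le C_{r_0}r^{5/2}\qquad\text{for almost every }t.
\end{equation}

The kernels of $\nabla e^{s\Delta}$ and of $e^{s\Delta}\mathbb P\Dv$, with $\mathbb P$ the Leray projection, are bounded by $C(|x|+\sqrt s)^{-4}$. By \eqref{sub}, their space-time convolutions with $1_Q(|u|^2+|\nabla d|^2)$ are bounded by $C\int_0^1s^{-3/4}ds<\infty$. Therefore $\nabla d$ is the sum of a bounded function and a solution of the heat equation. By \eqref{stat}, $u$ is the sum of a bounded field and a solution of the homogeneous Stokes system in $Q$ that belongs to $L^\infty_tL^2_x$. The latter is locally bounded, since it is divergence free and its vorticity solves the heat equation. This proves the claim.

At every singular point there are consequently arbitrarily small $r$ with
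$$\frac{\e_3}2r^3\le\iint_{Q_r}F+\int_{t_0-r^2}^{t_0+r^2}\|P\|_{L^{6/5}(B_r)}^2\,dt.$$
Here $F\in L^1_{\rm loc}$ is the sum of $|u|^2+|\nabla u|^2+|\nabla d|^2+|\tau|^2$ and the function in \eqref{L}. The right-hand side is superadditive on disjoint cylinders, because $2\ge6/5$.

Let $\mathcal K$ be a compact subset of $\Sing(u,d)$. For every small neighborhood $\mathcal U$ of $\mathcal K$, the Vitali covering lemma gives
$$\mathcal P^3(\mathcal K)\le C\Big(\iint_{\mathcal U}F+\|1_{\mathcal U}P\|_{L^2_tL^{6/5}_x}^2\Big)<\infty.$$
Thus $\mathcal K$ has zero Lebesgue measure. Shrinking $\mathcal U$ to $\mathcal K$ then yields $\mathcal P^3(\mathcal K)=0$, and Theorem \ref{T2} follows. \qed

\begin{thebibliography}{99}

\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 35 (1982), 771--831.

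\bibitem{CLL} Y. Chen, J. Li, F.-H. Lin, \emph{Partial regularity for weak heat flows into spheres}, Comm. Pure Appl. Math. 48 (1995), 429--448.

\bibitem{CS} Y. Chen, M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989), 83--103.

\bibitem{DHW} H. Du, X. Hu, C. Wang, \emph{Suitable weak solutions for the co-rotational Beris--Edwards system in dimension three}, Arch. Ration. Mech. Anal. 238 (2020), 749--803.

\bibitem{Er} J. L. Ericksen, \emph{Hydrostatic theory of liquid crystals}, Arch. Ration. Mech. Anal. 9 (1962), 371--378.

\bibitem{Fe} M. Feldman, \emph{Partial regularity for harmonic maps of evolution into spheres}, Comm. Partial Differential Equations 19 (1994), 761--790.

\bibitem{Fr} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958), 43--59.

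\bibitem{HW} J. Hineman, C. Wang, \emph{Well-posedness of nematic liquid crystal flow in $L^3_{\rm uloc}(\R^3)$}, Arch. Ration. Mech. Anal. 210 (2013), 177--218.

\bibitem{HLLW} T. Huang, F.-H. Lin, C. Liu, C. Wang, \emph{Finite time singularity of the nematic liquid crystal flow in dimension three}, Arch. Ration. Mech. Anal. 221 (2016), 1223--1254.

\bibitem{HuW} T. Huang, C. Wang, \emph{Blow up criterion for nematic liquid crystal flows}, Comm. Partial Differential Equations 37 (2012), 875--884.

\bibitem{KW} J. Kortum, C. Wang, \emph{Existence and compactness of global weak solutions of three-dimensional axisymmetric Ericksen--Leslie system}, arXiv:2403.18559.

\bibitem{LLWWZ} C.-C. Lai, F.-H. Lin, C. Wang, J. Wei, Y. Zhou, \emph{Finite time blowup for the nematic liquid crystal flow in dimension two}, Comm. Pure Appl. Math. 75 (2022), 128--196.

\bibitem{LR} C. Laurent, L. Rosier, \emph{Exact controllability of semilinear heat equations in spaces of analytic functions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 1047--1073.

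\bibitem{Le} F. M. Leslie, \emph{Some constitutive equations for liquid crystals}, Arch. Ration. Mech. Anal. 28 (1968), 265--283.

\bibitem{LiW} X. Li, D. Wang, \emph{Global strong solution to the density-dependent incompressible flow of liquid crystals}, arXiv:1202.1011.

\bibitem{Lin89} F.-H. Lin, \emph{Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena}, Comm. Pure Appl. Math. 42 (1989), 789--814.

\bibitem{Lin98} F.-H. Lin, \emph{A new proof of the Caffarelli--Kohn--Nirenberg theorem}, Comm. Pure Appl. Math. 51 (1998), 241--257.

\bibitem{LLW} F.-H. Lin, J. Lin, C. Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. 197 (2010), 297--336.

\bibitem{LL1} F.-H. Lin, C. Liu, \emph{Nonparabolic dissipative systems modeling the flow of liquid crystals}, Comm. Pure Appl. Math. 48 (1995), 501--537.

\bibitem{LL2} F.-H. Lin, C. Liu, \emph{Partial regularity of the dynamic system modeling the flow of liquid crystals}, Discrete Contin. Dynam. Systems 2 (1996), 1--22.

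\bibitem{LW} F.-H. Lin, C. Wang, \emph{Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math. 69 (2016), 1532--1571.

\bibitem{Lit} W. Littman, \emph{Boundary control theory for hyperbolic and parabolic partial differential equations with constant coefficients}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978), 567--580.

\bibitem{Ri} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995), 197--226.

\bibitem{Sh} B. Sharp, \emph{Higher integrability for solutions to a system of critical elliptic PDE}, Methods Appl. Anal. 21 (2014), 221--240.

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988), 485--502.

\end{thebibliography}

\end{document}
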